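# KPZ universality for zero-range processes with concave or convex jump rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the totally asymmetric zero-range process converges to the KPZ fixed point for every nondecreasing Lipschitz jump rate that is concave or convex and not linear. The rate and the density are fixed, and the limiting initial profile is any continuous function of at most linear growth. In particular, the current has Baik–Rains fluctuations in equilibrium and Tracy–Widom GOE fluctuations from flat data. For every nondecreasing Lipschitz rate we also prove the $t^{1/3}$ upper bound on current fluctuations. The proof turns an exponential-family covariance identity into an approximate duality between two different particle systems.

## 1. Introduction

### The model

There are $\eta_s(x)\in\mathbb Z_{\ge0}$ particles at site $x\in\mathbb Z$ at time $s$. A particle jumps from $x$ to $x+1$ at rate $g(\eta_s(x))$. The integer-valued height function satisfies $\eta_s(x)=h_s(x-1)-h_s(x)$, and $h_s(x)$ increases by one at each such jump. Heights are interpolated linearly between integers.

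Write $g'(k)=g(k+1)-g(k)$ and $g''=(g')'$. Our hypotheses are:

* **(A)** $g(0)=0<g(1)$, and $g'$ is nonnegative and bounded.
* **(B)** $g$ is concave or convex, and is not linear.

Examples are $k^\alpha$ with $0<\alpha<1$, $\log(1+k)$, and $\min(k,m)$. The last describes $m$-server queues in series.

The i.i.d. measures with marginals
$$\pi(k)\propto \frac{z^k}{g(1)\cdots g(k)},\qquad 0<z<\sup g,$$
are stationary. Each density $\rho\in(0,\infty)$ corresponds to one fugacity $z=H(\rho)$, which is also the mean current. Fix $\rho$, let $\chi$ be the variance of $\pi$, and put
$$v=H'(\rho)=z/\chi,\qquad \gamma=\tfrac12\chi^2H''(\rho).$$
Under (B), $\gamma\neq0$ (see Section 2.2). For a real scaling parameter $n\to\infty$, define
$$a=\operatorname{sgn}(\gamma)\sqrt{\frac{2}{\chi n}},\qquad T=\frac1{\gamma a^3}\asymp n^{3/2},$$
$$\bar h_s(x)=h_s(x)+\rho x-zs,\qquad \mathfrak h^n_t(x)=a\,\bar h_{tT}(nx+vtT).$$

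Let $\mathcal L$ be the directed landscape [DOV]. The KPZ fixed point started from $f$, independent of $\mathcal L$, is
$$\mathcal K_tf(x)=\sup_y\{f(y)+\mathcal L(y,0;x,t)\}.$$
We give $C(\mathbb R)$ the locally uniform topology and set $\|f\|_*=\sup_x|f(x)|/(1+|x|)$. Brownian motions are two-sided, with variance $2$ per unit length.

### Results

**Theorem 1.** Assume (A) and (B). Suppose the initial data are independent of the dynamics, $\mathfrak h_0^n\Rightarrow f$ in $C(\mathbb R)$, and $\|\mathfrak h_0^n\|_*$ is tight. Then for all $t_1,\dots,t_m>0$,
$$(\mathfrak h^n_0,\mathfrak h^n_{t_1},\dots,\mathfrak h^n_{t_m})\Rightarrow(f,\mathcal K_{t_1}f,\dots,\mathcal K_{t_m}f).$$

The known one-point laws of the fixed point [MQR] give the following consequence.

**Corollary 2.** Assume (A), (B) and $h_0(0)=0$. As $s\to\infty$,
$$\operatorname{sgn}(\gamma)\,\frac{h_s(\lfloor vs\rfloor)-(z-\rho v)s}{(|\gamma|s)^{1/3}}$$
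converges in law to the Baik–Rains distribution for stationary initial data. For flat data $h_0(x)=-\lfloor\rho x\rfloor$, the limiting distribution function is $r\mapsto F_{\rm GOE}(4^{1/3}r)$.

Let $Q_x(s)$ be the position of a second-class particle added at $x$ at time $0$.

**Theorem 3.** Assume (A) only. In the stationary process, for every $k>0$,
$$\mathbb E|Q_0(s)-vs|^k\le C_k(1+s)^{2k/3},\qquad \operatorname{Var}\big(h_s(\lfloor vs\rfloor)-h_0(0)\big)\le C(1+s)^{2/3}.$$
The constants are locally uniform in $\rho$. Under (B), lower bounds of the same orders hold for large $s$.

**Corollary 4.** Assume (A) and (B). Run finitely many copies in the basic coupling. Start the $i$-th at rescaled time $r_i$ from deterministic profiles that converge locally uniformly to $f_i$ with bounded $\|\cdot\|_*$. The profiles at rescaled times $t_i>r_i$ converge jointly in law to $\sup_y\{f_i(y)+\mathcal L(y,r_i;\cdot,t_i)\}$, with one common landscape $\mathcal L$.

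We do not treat step initial data or jumps in both directions.

### Previous results

Limit laws were known for exactly solvable rates. The rate $g(k)=\mathbf 1_{k\ge1}$ is equivalent to TASEP [FS, MQR]. The rate $g(k)=1-q^k$ is equivalent to $q$-TASEP [FV, IS]. Convergence to the KPZ fixed point is also known for other solvable models, including ASEP [ACH].

For non-solvable zero-range processes, the best result was that of Balázs, Komjáthy and Seppäläinen [BKS]. They obtained the exponents $1/3$ and $2/3$, without a limit law, when $g'(k+1)\le rg'(k)$ for some $r<1$. They left more general concave rates open. Exponents and tail bounds, again without limit laws, are known for a class of non-integrable diffusions [LNS, LS].

Quastel and Sarkar [QS] compare finite-range exclusion processes with TASEP, using their common invariant measures. For non-integrable processes their result needs random initial data. As recorded in [DZ], it applies in a regime that is perturbative around TASEP.

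Theorem 1 holds for a fixed model that need not be close to a solvable one or share its invariant measures, and it allows deterministic data. Theorem 3 settles the exponent problem of [BKS] for all nondecreasing concave rates.

### Method

Chaumont and Noack [CN], building on [CG, BCS], treat stationary weights as an exponential family. A covariance with the sufficient statistic then becomes the response to a monotone perturbation, weighted by a kernel $L_X$. We use the discrete version of this identity for arbitrary single-site functions, and iterate it.

We pair two independent systems through a soft maximum of the sum of their heights, and move time from one system to the other. Three integrations by parts remove all dependence on $g$. One error term remains: the overlap of a second-class particle with the location of the maximum. A Hessian inequality, which follows from (B), shows that this term vanishes. Taking the second system to be TASEP identifies the limit.

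Other ideas we draw on are Stein's method, Gärtner's exponential transform [G], block averaging as in the second-order Boltzmann–Gibbs principle [GJ], and comparison with TASEP [QS].

## 2. Preliminaries

For a sequence $B$, put $\|B\|_{BV}=\sup_x|B_x|+\sum_x|B_{x+1}-B_x|$.

### 2.1 Quoted facts

**Coupling** [A, BKS]. Attach to each site a planar Poisson process of unit intensity, called its clocks. A point $(s,u)$ at site $x$ causes a jump if $0<u\le g(\eta_{s-}(x))$. This basic coupling preserves the order of configurations and the order of height functions.

Given the trajectory of $\eta$, the second-class particle is a walk that jumps from $w$ to $w+1$ at rate $g'(\eta_s(w))$. With common clocks these walks coalesce when they meet. Hence $x\mapsto Q_x(s)$ is nondecreasing.

**Time reversal** [BS, Section 3]. The stationary process run backwards is the same process with jumps to the left. We may therefore first sample the configuration $\eta=\eta_s$ and then generate its past with independent clocks.

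Let $Q_x^*$ be the position at time $0$ of a second-class particle added at $x$ at time $s$. It is nondecreasing in $x$. Adding this particle raises $h_s(y)$ by $\mathbf 1_{y<x}$ and raises $h_0(y)$ by $\mathbf 1_{y<Q_x^*}$.

**The fixed point.** Let $\mathsf h$ be the TASEP height function of [MQR], and put
$$\mathsf h^n_t(x)=n^{-1/2}\big(\mathsf h_{2n^{3/2}t}(2nx)+n^{3/2}t\big).$$
If $\mathsf h_0^n\to f$ locally uniformly with bounded $\|\cdot\|_*$, then $\mathsf h_t^n\Rightarrow\mathcal K_tf$ in the local hypograph topology [MQR; NQR, Corollary 4.2]. The fixed point is invariant under spatial reflection [MQR].

The landscape is continuous, and for fixed $t$,
$$|\mathcal L(y,0;x,t)+(x-y)^2/t|\le C\log^2(2+|x|+|y|) \tag{1}$$
with a random finite $C$ [DOV, Corollary 10.7]. In particular, if $f_k\to f$ locally uniformly with bounded $\|\cdot\|_*$, then $\mathcal K_tf_k\to\mathcal K_tf$ locally uniformly.

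### 2.2 Integration by parts

Let $D_xF(\eta)=F(\eta+\delta_x)-F(\eta)$. For a function $u$ on $\mathbb Z_{\ge0}$, set
$$Su(k)=\frac1{\pi(k)}\sum_{j>k}u(j)\pi(j),\qquad D^*u(k)=\frac{g(k)}z\,u(k-1)-u(k).$$
Summation by parts and $g(k)\pi(k)=z\pi(k-1)$ give
$$\mathbb E[u(\eta(x))F]=\mathbb E[Su(\eta(x))\,D_xF]\quad\text{if }\mathbb Eu=0, \tag{2}$$
$$\mathbb E[u(\eta(x))\,D_xF]=\mathbb E[D^*u(\eta(x))\,F]. \tag{3}$$
Also $D^*Su=u$ for centered $u$, and $S(g-z)=z$.

The ratios $\pi(k+1)/\pi(k)$ are nonincreasing and eventually below $1$. Thus
$$\pi(j)/\pi(k)\le Ce^{-c(j-k)}\qquad(j\ge k). \tag{4}$$

The analogue of the kernel $L_X$ is $\tau=S(k-\rho)$, which also appears in [BS]. It is positive and has mean $\chi$. For $k\ge\rho$ we have $\tau(k)\ge(k+1-\rho)z/g(k+1)$. Together with (A) and (4), this gives
$$c\le\tau(k)\le C(1+k). \tag{5}$$
We use the variance formula of [BS, Theorems 2.1 and 2.2]:
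$$\operatorname{Var}(h_s(x)-h_0(0))=\mathbb E\big[\tau(\eta_0(0))\,|Q_0(s)-x|\big]. \tag{6}$$

Let $\kappa_3$ be the third cumulant of $\pi$, and let $j(k)=g(k)-z-v(k-\rho)$. Differentiating $H(\rho)=z$ twice in $\log z$ gives
$$2\gamma=z-v\kappa_3=\sum_k\pi(k)j(k)k^2. \tag{7}$$
The function $j$ is orthogonal to $1$ and $k$. If $g$ is concave and not linear, $j$ therefore has sign pattern $-,+,-$. Multiplying by the monic quadratic that vanishes at the two sign changes shows that $\gamma<0$. Likewise $\gamma>0$ in the convex case.

### 2.3 A Hessian inequality

Write $\nabla_x=a^{-1}D_x$.

**Lemma 5.** Assume (A) and (B). Fix a time $s$ and a site $x_0$, and let $c_x(\eta)=\mathbb P(Q_x^*>x_0\mid\eta)$. For every $\eta$, the matrix $(\nabla_yc_x)_{x,y}$ is symmetric and negative semidefinite.

*Proof.* Let $\eta^*_r$ be the reversed process started from $\eta$. Add two particles, at $x$ and $y$, and give priority to the one started at $y$. The other particle then ends to the right of $x_0$ with probability $c_x(\eta+\delta_y)$.

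Compare this pair with two walks that are independent given $\eta^*$, each jumping left from $w$ at rate $g'(\eta^*_r(w))$. The rates differ only when both particles are at the same site $w$. There the rate of the low-priority particle changes by $g''(\eta_r^*(w))$.

Let $k_r(x,w)$ be the transition kernel of one walk given $\eta^*$. Write $c^r$ for $c$ with time horizon $r$. All walk rates are bounded, so Duhamel's formula gives
$$D_yc_x=\int_0^s\mathbb E_\eta\sum_w k_r(x,w)\,k_r(y,w)\,g''(\eta^*_r(w))\,\big[c^{s-r}_{w-1}-c^{s-r}_w\big](\eta_r^*+\delta_w)\,dr .$$
The bracket is nonpositive, and $g''/a\ge0$. So $(\nabla_yc_x)$ is a mixture of the positive semidefinite matrices $k_r(\cdot,w)\otimes k_r(\cdot,w)$ with nonpositive weights. ∎

## 3. The upper bounds in Theorem 3

It suffices to treat even $k\ge2$. Use the reversed representation, with $\eta=\eta_s$, and set $Z_x=x-Q_x^*-vs$. By reflection, $Z_0$ has the law of $Q_0(s)-vs$.

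By (2),
$$\operatorname{Cov}(\eta_s(x),\eta_0(0))=\mathbb E[\tau(\eta(x))\mathbf 1_{Q_x^*=0}],\qquad \operatorname{Cov}(g(\eta_s(x)),\eta_0(0))=z\,\mathbb P(Q_x^*=0).$$
Translation invariance and (5) give
$$m(s):=\sum_x(x-vs)^k\operatorname{Cov}(\eta_s(x),\eta_0(0))=\mathbb E[\tau(\eta(0))Z_0^k]\ge c\,\mathbb EZ_0^k .$$
The drift of $\eta_s(x)$ is $g(\eta_s(x-1))-g(\eta_s(x))$. Since $Q^*_0$ has Poisson tails, we may differentiate termwise:
$$\begin{aligned}m'(s)&=z\,\mathbb E[(Z_0+1)^k-Z_0^k]-vk\,\mathbb E[\tau(\eta(0))Z_0^{k-1}]\\&=k\,\mathbb E[u(\eta(0))Z_0^{k-1}]+O\big((1+m)^{1-2/k}\big).\end{aligned}$$
Here $u=z-v\tau$ is centered. By translation invariance, for every integer $\ell\geq1$,
$$\mathbb E[u(\eta(0))Z_0^{k-1}]=\frac1\ell\,\mathbb E\sum_{x=1}^\ell u(\eta(x))Z_x^{k-1}.$$

Because $Q_x^*$ is monotone in $x$, the sequence $(Z_x^{k-1})_{1\le x\le\ell}$ has $BV$ norm at most $C(\ell+|Z_1|+|Z_\ell|)^{k-1}$. The largest absolute partial sum of the i.i.d. variables $u(\eta(x))$, $1\le x\le\ell$, has $L^k$ norm at most $C\sqrt\ell$. Summation by parts and Hölder's inequality therefore bound the last display by
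$$C\ell^{-1/2}(\ell+m^{1/k})^{k-1}.$$

Take $\ell=\lceil1+m^{1/k}\rceil$. Then $m'\le C(1+m)^{1-3/(2k)}$, so $m(s)\le C(1+s)^{2k/3}$. The variance bound follows from (6). All constants are locally uniform in $\rho$. ∎

## 4. Approximate duality

Fix $t>0$. Take two independent stationary processes satisfying (A) and (B), with possibly different rates and densities. Tildes mark the second process. Both have initial height $0$ at the origin.

By Donsker's theorem and Section 3, the pairs $(\mathfrak h^n_0,\mathfrak h^n_t)$ and $(\tilde{\mathfrak h}^n_0,\tilde{\mathfrak h}^n_t)$ are tight. We work along a subsequence on which they converge to $(\mathfrak h_0,\mathfrak h_t)$ and $(\tilde{\mathfrak h}_0,\tilde{\mathfrak h}_t)$. Each of these four functions has Brownian increments.

Fix points $y_0=0,y_1,\dots,y_d$, and put $Y_i=\mathfrak h_0(y_i)$ and $\tilde Y_i=\tilde{\mathfrak h}_0(y_i)$. Let $\Theta(Y,\tilde Y,M)$ be smooth and bounded, with bounded derivatives of all orders. Assume it is unchanged when one constant is added to $M$ and all the $Y_i$, or to $M$ and all the $\tilde Y_i$. With subscripts denoting partial derivatives, set
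$$N_\Theta=\sup_M\sum_i\big(|\Theta_{MY_i}|+|\Theta_{M\tilde Y_i}|\big).$$
For $\varepsilon>0$, let $V(x)=\varepsilon\sqrt{1+x^2}$.

**Proposition 6.**
$$\Big|\mathbb E\,\Theta\big(Y,\tilde Y,\max(\mathfrak h_t+\tilde{\mathfrak h}_0-V)\big)-\mathbb E\,\Theta\big(Y,\tilde Y,\max(\mathfrak h_0+\tilde{\mathfrak h}_t-V)\big)\Big|\le\frac{\varepsilon t}2\,\mathbb EN_\Theta .$$

The proof occupies the rest of this section.

### 4.1 The interpolation

Fix $\beta\ge1$. For $r\in[0,t]$ let
$$K_r=\lfloor vtT\rfloor-\Pi\big(v(t-r)T\big),$$
where $\Pi$ is an independent unit Poisson process. Define $\tilde K_r$ likewise, independently. For $r,r'\in[0,t]$, put
$$W_x=a\,\bar h_{rT}(x+K_r)+\tilde a\,\bar{\tilde h}_{r'\tilde T}(x+\tilde K_{r'})-V(x/n),$$
$$M=\frac1\beta\log\Big(\frac1n\sum_xe^{\beta W_x}\Big),\qquad p_x=\frac{e^{\beta W_x}}{\sum_ye^{\beta W_y}},\qquad P_x=\sum_{y<x}p_y .$$
For finite $n$, let $Y_i=a\bar h_0(\lfloor ny_i\rfloor)$, and define $\tilde Y_i$ likewise. Set
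$$\Phi(r,r')=\mathbb E\,\Theta(Y,\tilde Y,M).$$

The shifts $K_0,\tilde K_0$ are $O(n^{3/4})$ in probability. The linear growth of $V$ controls the tails of the sum defining $M$. Hence, as $n\to\infty$ and then $\beta\to\infty$, $\Phi(t,0)$ and $\Phi(0,t)$ converge to the two expectations in Proposition 6. We must bound $(\partial_r-\partial_{r'})\Phi$.

For fixed $r,r'$, condition on the two shifts and relabel the sites so that both vanish. Call the current configurations $\eta,\tilde\eta$, and generate their pasts by time reversal. By its invariance, $\Theta$ is a function of $\eta,\tilde\eta$ and the reversed clocks, and so are its derivatives. The operators $D_x,\tilde D_x$ act with the clocks held fixed.

All estimates below are uniform in $r,r'$ and the shifts. Unless stated otherwise, constants may depend on $\beta,\varepsilon,\Theta$, and $o(1)$ refers to $n\to\infty$.

Put $\zeta_x=a(\eta(x)-\rho)+\tilde a(\tilde\eta(x)-\tilde\rho)$. These variables are i.i.d. and centered, with variance $4/n$, and
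$$W_{x-1}-W_x=\zeta_x+V(x/n)-V((x-1)/n). \tag{8}$$

Call a family of functions $u=u_n(k,l)$ *tame* if
$$|u(k,l)|\le C(1+k+l)^Ce^{C(k+l)/\sqrt n},$$
and write $u_x=u(\eta(x),\tilde\eta(x))$. For each $q$, a tame family is bounded in $L^q$ for large $n$. By (4), the operators $S,D^*,\tilde S,\tilde D^*$ preserve tameness.

**Lemma 7.** Let $\Lambda_k=(kn,(k+1)n]\cap\mathbb Z$. For every $q<\infty$, every centered tame $u$, and large $n$,
$$\Big\|\max_{x\in\Lambda_k}np_x\Big\|_q\le Ce^{-c|k|},\qquad \Big\|\sup_y\Big|\sum_{x<y}p_xu_x\Big|\Big\|_q\le Cn^{-1/2}.$$

*Proof.* Let $\Omega_k$ be the oscillation of $W$ on $\Lambda_k$, and let $x_k=\max\Lambda_k$. By Doob's inequality, each exponential moment of $\Omega_k$ is bounded uniformly in $k$ and large $n$. We have
$$\max_{\Lambda_k}np_x\le Ce^{\beta\Omega_k}\min\{1,\,e^{\beta(W_{x_k}-W_{x_0}+\Omega_k+\Omega_0)}\}.$$
For small $\lambda>0$, $\mathbb Ee^{\lambda(W_{x_k}-W_{x_0})}\le Ce^{(C\lambda^2-\lambda\varepsilon)|k|}$. The first bound follows from Hölder's inequality and $\min(1,y)\le y^\delta$ with $\delta$ small.

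On $\Lambda_k$, write $p_x=p_{x_k}e^{\beta(W_x-W_{x_k})}$. The exponential depends only on sites to the right of $x$. So the partial sums of $e^{\beta(W_x-W_{x_k})}u_x$, taken from right to left, form a martingale. By Burkholder's inequality its maximum has $L^{2q}$ norm $O(\sqrt n)$. Multiply by $p_{x_k}$ and sum over $k$. ∎

### 4.2 The time derivative

Let $b=\beta a$ and $F_x=\Theta_Mp_x$. Define
$$w(k)=(e^b-1)g(k)-bz-v\big(e^{b(k-\rho)}-1\big),$$
and define $\tilde w$ likewise. We claim that
$$(\partial_r-\partial_{r'})\Phi=\frac1\beta\sum_x\mathbb E\big[(Tw_x-\tilde T\tilde w_x)F_x\big]+o(1). \tag{9}$$

Multiplying $e^{\beta M}$ by $1+y$ changes $\Theta$ by $\beta^{-1}\Theta_My+O(y^2)$, uniformly in $y>-1$. There are three contributions to $\partial_r\Phi$.

* A particle jump at $x$ has rate $Tg(\eta(x))$ and has $y=(e^b-1)p_x$.
* The centering contributes $-Taz\,\Theta_M$.
* The shift contributes $vT[\Theta(K_r)-\Theta(K_r-1)]$. Replacing $K_r$ by $K_r-1$ has $y=\sum_xp_x(e^{b(\eta(x)-\rho)}-1)$, whose $L^2$ norm is $O(1/n)$ by Lemma 7.

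By Lemma 7, the quadratic errors total $O(Tn^{-2})=o(1)$. The same calculation applies to $\partial_{r'}\Phi$, which proves (9). To justify the differentiation, first restrict the sum defining $M$ to a finite interval, and then remove the restriction using the bounds in the proof of Lemma 7.

We next record the derivatives of $F_x$. Write $Y_i=a\bar h_0(x_i')$ in the relabelled sites, and let $I_{i,y}=\mathbf 1\{Q_y^*>x_i'\}$. This indicator is nondecreasing in $y$.

Adding a particle to $\eta$ at $y\le x$ increases $Y_i$ by $aI_{i,y}$. It multiplies $e^{\beta M}$ by $1+(e^b-1)P_y$ and divides $p_x$ by the same factor. Taylor's formula gives
$$\nabla_yF_x=p_x\Big[\sum_i\Theta_{MY_i}I_{i,y}+(\Theta_{MM}-\beta\Theta_M)P_y+a\,R(I_{\cdot,y},P_y)\Big],\qquad y\le x. \tag{10}$$
The random function $R$ does not depend on $x$ or $y$. It and its first derivatives are bounded by a deterministic constant. The analogous formula holds for $\tilde\nabla_yF_x$.

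Subtracting the two formulas cancels the term with $P_x$:
$$(\nabla_x-\tilde\nabla_x)F_x=p_xB_x,\qquad B_x=\sum_i\big(\Theta_{MY_i}I_{i,x}-\Theta_{M\tilde Y_i}\tilde I_{i,x}\big)+B'_x, \tag{11}$$
where $\|B'\|_{BV}\le Cn^{-1/2}$.

### 4.3 Removing the dependence on the rates

Let $\langle u\rangle(\lambda,\tilde\lambda)$ be the mean of $u$ at fugacities $z(1+\lambda)$ and $\tilde z(1+\tilde\lambda)$. For tame $u$ it is analytic in a fixed complex neighbourhood of $0$, and
$$\langle D^*u\rangle=\lambda\langle u\rangle,\qquad\langle\tilde D^*u\rangle=\tilde\lambda\langle u\rangle. \tag{12}$$

**Lemma 8.** Suppose $u$ is tame and $\langle u\rangle=O(n^{-3/2})$ for complex $|\lambda|,|\tilde\lambda|\le n^{-1/2}$. Then $n\sum_x\mathbb E[u_xF_x]\to0$.

*Proof.* Center $u$ in one variable at a time and use $D^*S=\mathrm{id}$. This gives $u=\mathbb Eu+D^*u_1+\tilde D^*u_2$ with $u_1,u_2$ tame. Doing this three times gives, in multi-index notation,
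$$u=\sum_{|\alpha|\le2}m_\alpha(D^*,\tilde D^*)^\alpha1+\sum_{|\alpha|=3}(D^*,\tilde D^*)^\alpha u_\alpha$$
with $u_\alpha$ tame. By (12), the $m_\alpha$ are Taylor coefficients of $\langle u\rangle$. Cauchy's estimates give $m_\alpha=O(n^{(|\alpha|-3)/2})$.

By (10), $\sum_x|F_x|\le C$ and $\sum_x(|D_xF_x|+|\tilde D_xF_x|)\le Cn^{-1/2}$. With (3), this handles $|\alpha|\le1$. It remains to prove
$$\sum_x\mathbb E[D^1_xD^2_xF_x]=o(n^{-1/2}),\qquad\sum_x\mathbb E[f_x\,D^1_xD^2_xD^3_xF_x]=o(n^{-1}), \tag{13}$$
where $f$ is tame and each $D^j$ is $D$ or $\tilde D$.

The sequence $\nu_y=P_y+\sum_i(I_{i,y}+\tilde I_{i,y})$ is bounded and nondecreasing. By (10), for $x-\ell\le y\le x$,
$$|(D^j_x-D^j_y)F_x|\le Cn^{-1/2}p_x(\nu_x-\nu_{x-\ell}).$$
Moreover $\sum_x(\nu_x-\nu_{x-\ell})\le C\ell$. Let $\bar D^j_x$ be an average of $D^j_y$ over such $y$, and let $G_x$ be uniformly bounded in $L^{200}$. Then
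$$\sum_x\mathbb E\big|G_x(D^j_x-\bar D^j_x)F_x\big|\le C\ell n^{-1/2}\,\mathbb E\sup_xp_x|G_x|\le C\ell\,n^{-3/2+1/100}. \tag{14}$$
For the last step, bound the supremum by the $\ell^{100}$ norm and use Lemma 7.

Take $\ell_1=\lceil n^{2/5}\rceil$ and $\ell_2=\lceil n^{2/3}\rceil$. Let $\bar D_x^1$ average over the $\ell_1$ sites immediately to the left of $x$. Let $\bar D_x^2$ average over the next $\ell_2$ sites to the left. All these operators commute, and
$$D^1_xD^2_xD^3_x=D^2_xD^3_x(D^1_x-\bar D^1_x)+\bar D^1_xD^3_x(D^2_x-\bar D^2_x)+\bar D^1_x\bar D^2_xD^3_x .$$

In each term, move the first two operators off $F_x$ using (3). An operator at $x$ replaces $f$ by another tame function. An operator $\bar D^j_x$ becomes multiplication by an average of $\ell_j$ independent centered variables, namely $g(\eta(y))/z-1$ or its tilde version. This average is $O(\ell_j^{-1/2})$ in every $L^q$.

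By (14) and Lemma 7, the second sum in (13) is at most a constant times
$$n^{-3/2+1/100}\big(\ell_1+\ell_1^{-1/2}\ell_2\big)+(\ell_1\ell_2n)^{-1/2}=O(n^{-31/30+1/100})=o(n^{-1}).$$
For the first sum, write $D^1_xD^2_x=D^2_x(D^1_x-\bar D^1_x)+\bar D^1_xD^2_x$. The same argument gives $O(\ell_1n^{-3/2+1/100}+(\ell_1n)^{-1/2})=O(n^{-7/10})$. ∎

We apply Lemma 8 to the tame function
$$u=\frac{Tw-\tilde T\tilde w}{\beta n}-\frac1{2\beta}\Big(\frac{D^*}a-\frac{\tilde D^*}{\tilde a}\Big)(e^{\beta\zeta}-1).$$
To check its hypothesis, put
$$\theta=\log(1+\lambda),\qquad\varphi(\theta)=\log\mathbb Ee^{\theta(\eta(0)-\rho)},\qquad\Gamma(\theta)=z(e^\theta-1-\theta)-v\varphi(\theta).$$
By $z=v\chi$ and (7), $\Gamma(\theta)=\gamma\theta^3/3+O(\theta^4)$. For $|\lambda|\le n^{-1/2}$ we have $\varphi(\theta+b)-\varphi(\theta)=O(1/n)$. Therefore
$$\langle w\rangle=\Gamma(\theta+b)-\Gamma(\theta)+O(n^{-2})=\gamma b\big(\lambda^2+\lambda b+b^2/3\big)+O(n^{-2}).$$

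Write $\mu=\lambda/a$ and $\tilde\mu=\tilde\lambda/\tilde a$, which are bounded. Using $T\gamma a^3=1$ and $a^2\chi=2/n$, we get
$$\frac{T\langle w\rangle}{\beta n}=\frac{\mu^2+\beta\mu+\beta^2/3}n+O(n^{-3/2}),$$
$$\langle e^{\beta\zeta}-1\rangle=\frac{2\beta}n(\mu+\tilde\mu+\beta)+O(n^{-3/2}).$$
Now
$$(\mu^2+\beta\mu)-(\tilde\mu^2+\beta\tilde\mu)=(\mu-\tilde\mu)(\mu+\tilde\mu+\beta),$$
so (12) gives $\langle u\rangle=O(n^{-3/2})$.

Combining Lemma 8 with (3), (9) and (11),
$$(\partial_r-\partial_{r'})\Phi=\frac n{2\beta}\,\mathbb E\sum_x(e^{\beta\zeta_x}-1)p_xB_x+o(1).$$
By (8), $|e^{\beta\zeta_x}p_x-p_{x-1}|\le(e^{\beta\varepsilon/n}-1)p_{x-1}$. Also $\sup_x|B_x|\le N_\Theta+O(n^{-1/2})$. Summation by parts yields
$$|(\partial_r-\partial_{r'})\Phi|\le\frac\varepsilon2\,\mathbb EN_\Theta+\frac n{2\beta}\,\mathbb E\sum_xp_x|B_{x+1}-B_x|+o(1). \tag{15}$$

### 4.4 The overlap term

Let $\mathsf B,\mathsf B'$ be independent Brownian motions. Let $\mathsf p$ be the probability density proportional to $e^{\beta(\mathsf B+\mathsf B'-V)}$, and set
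$$\omega(\beta)=\mathbb E\iint \mathsf p(x)\mathsf p(y)\,|V'(x)-V'(y)|\,dx\,dy .$$
As $\beta\to\infty$, $\mathsf p$ concentrates at the almost surely unique maximizer of $\mathsf B+\mathsf B'-V$. Hence $\omega(\beta)\to0$.

**Lemma 9.** Let $c_x$ be as in Lemma 5. Uniformly in the time and the site $x_0$,
$$\frac n\beta\,\mathbb E\sum_xp_x(c_{x+1}-c_x)\le\omega(\beta)+o(1).$$
The same holds for the second process.

*Proof.* Put $\tau_x=\tau(\eta(x))/\chi$, and define $\tilde\tau_x$ likewise. Let
$$A=\sum_x\tau_xp_x,\qquad\hat p_x=\frac{\tau_xp_x}A,\qquad\hat P_x=\sum_{y<x}\hat p_y,\qquad\hat c_x=c_x-\sum_y\hat p_yc_y .$$
Then $A\ge c$, $\sum_x\hat p_x\hat c_x=0$ and $\|\hat c\|_{BV}\le2$.

The variables $\tau_x$, $\tilde\tau_x$ and $n\zeta_x^2/4$ are tame with mean $1$. By Lemma 7, $A\to1$ and $\sup_x|P_x-\hat P_x|\to0$ in every $L^q$. Lemma 7 and summation by parts also give the following rule.

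$(\ast)$ In a sum against a random sequence of uniformly bounded $BV$ norm, each of the weights $p_x$, $\tau_xp_x$, $\tilde\tau_xp_x$ and $n\zeta_x^2p_x/4$ can be replaced by $\hat p_x$, with an error that is $o(1)$ in $L^1$.

*Step 1: expansion.* By summation by parts and (8), the quantity to be bounded is
$$\frac n\beta\,\mathbb E\sum_x(p_{x-1}-p_x)\hat c_x=\mathbb E\sum_xp_x\hat c_x\Big(n\zeta_x+\frac\beta2n\zeta_x^2+V'(x/n)\Big)+o(1).$$
The middle term is $o(1)$ by $(\ast)$. Also $\sum_xp_x\hat c_x=o(1)$ by $(\ast)$. So the last term is at most
$$\mathbb E\sum_{x,y}p_xp_y|V'(x/n)-V'(y/n)|+o(1)=\omega(\beta)+o(1),$$
by Donsker's theorem and Lemma 7. By (2), the first term equals
$$2\,\mathbb E\sum_x(\tau_x\nabla_x+\tilde\tau_x\tilde\nabla_x)(p_x\hat c_x). \tag{16}$$
It remains to show that (16) is at most $o(1)$.

*Step 2: the Hessian term.* Let a superscript $+$ denote evaluation at $\eta+\delta_x$. The discrete product rule gives
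$$\nabla_x(p_x\hat c_x)=p_x\Big[\nabla_xc_x-\sum_y\hat p_y\nabla_xc_y\Big]+(\nabla_xp_x)\hat c_x^+-p_x\sum_y(\nabla_x\hat p_y)c_y^+. \tag{17}$$
Multiply the first term by $\tau_x$ and sum over $x$. By Lemma 5 the result is
$$\frac A2\sum_{x,y}\hat p_x\hat p_y\big(\nabla_xc_x+\nabla_yc_y-2\nabla_xc_y\big)\le0 .$$

*Step 3: replacing $c^+$ by $c$.* Semidefiniteness gives $2|D_xc_y|\le|D_xc_x|+|D_yc_y|$, and the diagonal entries have a common sign. By (3), monotonicity of $c_x$, and summation by parts,
$$\sum_{x\in\Lambda_k}\mathbb E|D_xc_x|=\Big|\mathbb E\sum_{x\in\Lambda_k}\Big(\frac{g(\eta(x))}z-1\Big)c_x\Big|\le C\sqrt n .$$
Since $|D_xc_x|\le1$, Cauchy–Schwarz on each block and Lemma 7 give
$$\mathbb E\sum_x\tau_xp_x\Big(|D_xc_x|+\sum_y\hat p_y|D_xc_y|\Big)\le2\,\mathbb E\sum_x\tau_xp_x|D_xc_x|\le Cn^{-1/4}. \tag{18}$$

*Step 4: the remaining terms cancel.* Adding a particle at $x$ multiplies $e^{\beta W_y}$ by $e^b$ for $y<x$. It changes $\tau_x$ by $O(1+\eta(x))$. Hence
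$$\nabla_xp_x=-\beta p_x\big(P_x+O(n^{-1/2})\big),$$
$$\sum_y\big|\nabla_x\hat p_y-\beta\hat p_y(\mathbf 1_{y<x}-\hat P_x)\big|\le Cn^{-1/2}+Cn^{1/2}p_x(1+\eta(x)).$$
Define
$$\Xi_x=\hat P_x\hat c_x+\sum_{y<x}\hat p_y\hat c_y .$$
By these estimates, (18) and Lemma 7, the last two terms of (17) contribute $-2\beta\,\mathbb E\sum_x\tau_xp_x\Xi_x+o(1)$ to (16).

Since $c$ does not depend on $\tilde\eta$, the tilde part of (16) is $-2\beta\,\mathbb E\sum_x\tilde\tau_xp_x\Xi_x+o(1)$, by the same computation.

The sequence $\Xi$ has bounded $BV$ norm, so by $(\ast)$ both weights can be replaced by $\hat p_x$. Exchanging the order of summation,
$$\sum_x\hat p_x\Xi_x=\sum_x\hat p_x\hat c_x(1-\hat p_x)=-\sum_x\hat p_x^2\hat c_x .$$
This is $O(1/n)$ in $L^1$ by Lemma 7. ∎

**End of the proof of Proposition 6.** Insert (11) into (15). The remainder $B'$ contributes at most $Cn^{1/2}\,\mathbb E\sup_xp_x=o(1)$.

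For the indicator terms, bound the derivatives of $\Theta$ by their suprema. The weights $p_x$ depend only on $(\eta,\tilde\eta)$, and $\mathbb E[I_{i,x}\mid\eta,\tilde\eta]$ has the form $c_x$. Lemma 9 gives
$$|(\partial_r-\partial_{r'})\Phi|\le\frac\varepsilon2\,\mathbb EN_\Theta+C_\Theta\,\omega(\beta)+o(1),$$
where $C_\Theta$ does not depend on $\beta$. Integrate along $r+r'=t$. Let $n\to\infty$ and then $\beta\to\infty$. ∎

## 5. The stationary limit

**Proposition 10.** Under (A) and (B), the stationary process with $h_0(0)=0$ satisfies $(\mathfrak h^n_0,\mathfrak h^n_t)\Rightarrow(\mathsf B,\mathcal K_t\mathsf B)$.

*Proof.* **The reference model.** First take $g(k)=\mathbf 1_{k\ge1}$ and $\rho=1$. Then $z=1/2$, $v=1/4$, $a=-n^{-1/2}$ and $T=2n^{3/2}$.

The points $h_s(x)-x$, $x\in\mathbb Z$, form a TASEP. Its initial law is Bernoulli$(1/2)$, conditioned to have a particle at $0$. Its height at the point $h_s(x)-x$ is $-x-h_s(x)+O(1)$. At lattice points this reads
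$$\mathfrak h_t^n(y)=\mathsf h_t^n\Big(-y-\frac{\mathfrak h_t^n(y)}{2\sqrt n}\Big)+O(n^{-1/2}).$$
Tightness and the TASEP theorem, applied conditionally on the initial data, prove the proposition for this model.

**Removing the cutoff.** Now let the first process be arbitrary, and let the second be the reference model. In Proposition 6 take
$$\Theta=F(Y-Y_0)\,G(\tilde Y-\tilde Y_0)\,\psi(M-Y_0-\tilde Y_0)\,\frac{R_L}{1+R_L/K},$$
$$R_L=\exp\Big\{\tilde{\mathfrak h}_0(0)-\tfrac12\tilde{\mathfrak h}_0(L)-\tfrac12\tilde{\mathfrak h}_0(-L)-\tfrac L2\Big\}.$$
Here $F,G,\psi$ are fixed bounded smooth functions with bounded derivatives, and we add $\pm L$ to the points $y_i$.

Since $\mathbb ER_L=1$, we have $\mathbb EN_\Theta\le C$ uniformly in $K,L,\varepsilon$. Let $K\to\infty$. By the Cameron–Martin formula, weighting by $R_L$ turns $\tilde{\mathfrak h}_0$ into $\mathsf B'(x)-\min(|x|,L)$.

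Next let $L\to\infty$. For fixed $\varepsilon$, (1) and the sublinear growth of Brownian motion keep all maximizers in a random compact set. Finally let $\varepsilon\downarrow0$, using monotone convergence of the maxima.

Put $\mathfrak g(x)=\mathsf B'(x)-|x|$, which is independent of $(\mathfrak h_0,\mathfrak h_t)$. We obtain
$$\big(\mathfrak h_0,\ \mathfrak g,\ \max(\mathfrak h_t+\mathfrak g)\big)\overset d=\big(\mathfrak h_0,\ \mathfrak g,\ \max(\mathfrak h_0+\mathcal K_t\mathfrak g)\big). \tag{19}$$
The law on the right depends on neither the model nor the subsequence.

**Identification.** The law on the left of (19) determines that of $(\mathfrak h_0,\mathfrak h_t)$. To see this, fix distinct points $x_0=0,x_1,\dots,x_m$ and reals $r_0,\dots,r_m$. Put
$$\phi_k(x)=\max\Big\{-k-|x|,\ \max_j\big(r_0-r_j-k|x-x_j|\big)\Big\}.$$
For large $k$ we have $\phi_k(0)=0$, and $\|\mathfrak g-\phi_k\|_*<\delta$ has positive probability for every $\delta>0$. Condition on this event, let $\delta\to0$, and then let $k\to\infty$. This recovers the joint law of $\mathfrak h_0$ and $\max_j(\mathfrak h_t(x_j)-r_j)$, and hence all finite-dimensional distributions.

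So every subsequential limit, for every model, has the same law as the limit of the reference model. ∎

**The lower bounds in Theorem 3.** The Baik–Rains law is nondegenerate, so Proposition 10 and Fatou's lemma give the lower bound for the variance. By (6) and Cauchy–Schwarz, $\mathbb E|Q_0(s)-vs|^2\ge cs^{4/3}$. The fourth-moment upper bound and the Paley–Zygmund inequality then give $\mathbb P(|Q_0(s)-vs|\ge cs^{2/3})\ge c$. ∎

## 6. Proof of Theorem 1

### Step 1: Brownian data with a corner

Fix $\lambda\in\mathbb R$. Take $h_0(0)=0$ and independent occupation numbers, with fugacity $ze^{-\lambda a/2}$ at sites $y>0$ and $ze^{\lambda a/2}$ at sites $y\le0$. Then $\mathfrak h_0^n\Rightarrow\mathsf B+\lambda|\cdot|$. By Kolmogorov's maximal inequality, this convergence also holds in the norm $\|\cdot\|_*$. We claim that
$$(\mathfrak h_0^n,\mathfrak h_t^n)\Rightarrow\big(\mathsf B+\lambda|\cdot|,\ \mathcal K_t(\mathsf B+\lambda|\cdot|)\big). \tag{20}$$

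First change the fugacities only on $(-Ln,Ln]$. Up to rounding, the resulting law has density proportional to $\exp\{\frac\lambda2(\mathfrak h_0^n(L)+\mathfrak h_0^n(-L))\}$ with respect to the stationary law. These densities are bounded in $L^2$. So Proposition 10 gives (20) with $|\cdot|$ replaced by $\min(|\cdot|,L)$.

We now estimate the effect of the sites $y>Ln$. Fix $J>0$, and let $x$ be a site within $Jn+1$ of $vtT$. By (2), the derivative of $\mathbb E[h_{tT}(x)-h_0(0)]$ in the log-fugacity at $y$ is
$$-\mathbb E\big[\tau(\eta_0(y))\,\mathbf 1\{Q_y(tT)\le x\}\big], \tag{21}$$
with $\tau$ taken at the fugacity of site $y$.

Every intermediate product measure lies between the two stationary measures with fugacities $ze^{\pm\lambda a/2}$. Their characteristic speeds are $v+O(n^{-1/2})$. Since $g'$ is monotone, ordered backgrounds give ordered jump rates for the second-class particle. Thus $Q_y$ can be coupled to lie between the second-class particles of these two stationary systems.

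For large $L$, Theorem 3 gives $\mathbb P(Q_y(tT)\le x)\le C(n/y)^6$. By Cauchy–Schwarz, (21) is $O((n/y)^3)$. So changing all fugacities to the right of $Ln$ changes the mean rescaled height by at most
$$Ca^2\sum_{y>Ln}(n/y)^3\le CL^{-2}.$$
The passage to infinitely many sites is valid because discrepancies jump at bounded rates.

Under the monotone coupling, the change in height has one sign and is monotone in $x$. So $CL^{-2}$ also bounds its expected supremum on the rescaled interval $[-J,J]$. The sites $y\le-Ln$ are handled in the same way. Letting $L\to\infty$ proves (20).

These processes stay between two stationary configurations with densities $\rho+O(n^{-1/2})$. Together with tightness of $\mathfrak h^n_t(0)$, this shows that $\|\mathfrak h_t^n\|_*$ is tight.

### Step 2: deterministic data

Suppose $\mathfrak h_0^n\to f$ locally uniformly and $\|\mathfrak h_0^n\|_*\le A$. For $k\ge1$, choose continuous functions $f_k^\pm$ with $\|f_k^\pm\|_*\le A+1$ such that:

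* $f_k^\pm=f\pm1/k$ on $[-k,k]$;
* $\pm(f_k^\pm-f)\ge1/k$ everywhere;
* $f_k^\pm(x)=\pm(A+1)(1+|x|)$ for $|x|\ge k+1$.

Take the data of Step 1 with $\lambda=\pm(A+1)$. Shift their heights by integers so that the rescaled values at $0$ tend to $f_k^\pm(0)$. Condition them to lie within $\|\cdot\|_*$-distance $\delta_k$ of $f_k^\pm$. Here $0<\delta_k<1/(2k(k+2))$ is chosen so that the boundary of this event has limiting probability zero. The event itself has positive limiting probability.

Call the conditioned processes $\mathfrak h^{n,k,\pm}$. For large $n$, the inequalities
$$\mathfrak h^{n,k,-}\le\mathfrak h^n\le\mathfrak h^{n,k,+}$$
hold at time $0$. Under the basic coupling they hold at all times.

By (20) and (1), both $\mathfrak h_t^{n,k,\pm}$ converge in law to $\mathcal K_tf$ as $n\to\infty$ and then $k\to\infty$. The same is true along a sequence $k=k(n)$ that grows slowly enough. Any joint limit consists of two ordered functions with the same law, so the two are equal. Hence $\mathfrak h_t^n\Rightarrow\mathcal K_tf$. The sandwich with $k=1$ shows that $\|\mathfrak h_t^n\|_*$ is tight.

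### Step 3: random data and several times

For random data, apply Skorokhod representation along subsequences to $(\mathfrak h_0^n,\|\mathfrak h_0^n\|_*)$, and use Step 2 conditionally. This gives joint convergence with the initial data.

It also shows that the hypotheses of the theorem hold again at time $t$. Recentering at that time costs only $O(1/n)$ in space and $O(n^{-1/2})$ in height. The Markov property and induction on the number of times complete the proof. ∎

## 7. Proof of Corollary 4

We use the characterization of Dauvergne and Zhang [DZ, Theorem 1.3 and Corollary 1.5]. Let $\mathrm{NW}$ be the set of functions that take rational values at finitely many rational points and equal $-\infty$ elsewhere. Suppose random operators $\mathcal K_{r,t}$ on $\mathrm{NW}$, indexed by a countable dense set of times, satisfy the following:

1. They have KPZ fixed point marginals.
2. They are independent over disjoint time intervals.
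3. They commute with adding rational constants.
4. If $\phi'\le\mathcal K_{r,s}\phi$, then $\mathcal K_{s,t}\phi'\le\mathcal K_{r,t}\phi$.

Then they are given by the variational formula with a single directed landscape. The formula extends to a continuous $f$ of linear growth if $\mathcal K_{r,t}f$ has the fixed point law and dominates $\mathcal K_{r,t}\phi$ for all $\phi\le f$ in $\mathrm{NW}$.

Choose the set of times to contain all $r_i,t_i$. For $\phi\in\mathrm{NW}$, put $\phi_k(x)=\max_y(\phi(y)-k|x-y|)$. For large $n$, rounding turns this Lipschitz function into an admissible height function.

By Theorem 1, along a subsequence, the coupled evolutions of all the $\phi_k$ and $f_i$ converge jointly, together with their norms $\|\cdot\|_*$. Call the limits $\mathcal K_{r,t}\phi_k$ and $\mathcal K_{r_i,t_i}f_i$. Define $\mathcal K_{r,t}\phi$ as the decreasing limit of $\mathcal K_{r,t}\phi_k$.

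Property 1 follows from Theorem 1 and (1). Properties 2 and 3 are inherited from the basic coupling.

For property 4, suppose $\phi'\le\mathcal K_{r,s}\phi$, and fix $k$ and $\delta>0$. The profiles approximating $\mathcal K_{r,s}\phi_k$ converge locally uniformly with bounded $\|\cdot\|_*$. So for large $j$ they eventually dominate $\phi'_j-\delta$. Order preservation gives $\mathcal K_{s,t}\phi'-\delta\le\mathcal K_{r,t}\phi_k$. Now let $\delta\to0$ and $k\to\infty$.

The same argument shows that $\mathcal K_{r_i,t_i}\phi\le\mathcal K_{r_i,t_i}f_i$ whenever $\phi\le f_i$. The characterization therefore identifies every subsequential limit. ∎
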